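# Regularity of Subsonic Entropy Solutions and Transonic Shocks for the Two-Dimensional Self-Similar and Steady Euler Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper is concerned with bounded measurable entropy solutions of the two-dimensional Euler equations, self-similar or steady, isentropic or full. We prove that such a solution produces no entropy wherever it is subsonic and free of backflow. If it is strictly subsonic there, its pressure and flow direction are Lipschitz continuous and its streamlines are smooth. No continuity, bounded variation, or smallness is assumed, and the Lipschitz regularity is optimal. We also prove that a transonic shock with smooth upstream flow is $C^\infty$, with smooth flow behind it, if it is $C^1$ with continuous flow behind it. For all but finitely many shock angles, it is enough that the shock be a flat Lipschitz graph and the solution be close in $L^\infty$ to a planar shock. In particular, the curved shock in every regular reflection solution of the isentropic Euler system is $C^\infty$, as expected by Chen, Feldman, and Xiang, and their low regularity theorem holds without its smoothness hypotheses. The proof rests on an inequality between two subsonic states on one streamline.

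## 1. Introduction

This paper is concerned with how regular an entropy solution of the two-dimensional Euler equations must be in its subsonic region. The question underlies the theory of Riemann problems and transonic shocks. In the regular shock reflection problem, for instance, the unknown part of the flow occupies a subsonic domain $\Omega$ bounded by a curved shock, walls, and possibly a sonic arc. For potential flow, Chen and Feldman [4, 5] constructed global solutions and showed that the flow in $\Omega$ and the interior of the shock are $C^\infty$.

For the Euler equations, Serre [26] found by a formal computation that the vorticity created by the shock cannot be square integrable. Chen, Feldman, and Xiang [6] recently proved that the velocity is indeed not in $H^1(\Omega)$. They assume that the shock is $C^2$ and that, near the shock and the sonic arc, the solution is Lipschitz, and $C^1$ away from the corners. They expect the shock to be $C^\infty$, and leave open what regularity does hold in $\Omega$. Steady subsonic flows and transonic shocks have likewise been studied in piecewise smooth classes; see [3, 7, 18].

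What is known about general entropy solutions gives little reason to expect any regularity. Convex integration yields highly oscillatory entropy solutions of the time-dependent equations [13], even for Riemann data [8]. It also yields steady weak solutions [10, 22], and entropy solutions of a one-dimensional hyperbolic system [24]. Anomalous entropy production has been excluded under Besov assumptions of Onsager type [15, 19]. Elling and Roberts [17] obtained regularity from an $L^\infty$ assumption for flows that depend only on the polar angle and are close to a supersonic state.

We prove that the subsonic region is different. If the velocity of a bounded entropy solution is subsonic and stays in a half-plane, no entropy is produced. If it is strictly subsonic, the pressure and the flow direction are Lipschitz, and all remaining irregularity is carried along smooth streamlines (Theorem 3.2). Thus there are no wild solutions in such a region. For self-similar solutions of small amplitude, the hypotheses hold automatically in the sonic disk, apart from a small core and a thin outer layer. We then prove that transonic shocks are smooth (Theorem 4.1), and apply this to shock reflection (Theorem 5.2).

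The main idea is to compare a state $U$ with a state $U'$ further down the same streamline. If both are subsonic, the second law makes
$$v\cdot(v'-v)+\frac{p'-p}{\rho}$$
negative by an amount comparable to the entropy produced between them. However, the conservation laws determine the average of this quantity to first order in the distance, and the value leaves no room for entropy production.

Several tools are borrowed. The concavity behind the inequality is that of the classical variational principle for subsonic flow [27]. Two-point identities for anomalous dissipation appear in [16]. Lagrangian coordinates for bounded solutions go back to Wagner [28], and were used for transonic shocks in [3]. Differentiating only along streamlines follows [9, 11], and the Rellich identity in §4 is modeled on [23].

We do not address the existence of regular reflection solutions. Our results also give no information at stagnation points, where the vortical singularity is expected to lie.

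Entropy solutions and Lagrangian coordinates are introduced in §2. The main theorem is proved in §3, shocks are treated in §4, and applications are given in §5. Appendix A collects the linear estimates.

## 2. The Euler Systems and Entropy Solutions

### 2.1. The equations

We consider a polytropic gas, $p=e^S\rho^\gamma/\gamma$ with $\gamma>1$. The sound speed is $c=\sqrt{\gamma p/\rho}$, and the enthalpy $h=c^2/(\gamma-1)$, as a function of $(p,S)$, satisfies
$$h_p=\frac1\rho,\qquad h_{pp}=-\frac1{\rho^2c^2},\qquad h_S=\frac h\gamma. \tag{2.1}$$

Write $\xi=(x,y)$. For self-similar flow, $\xi$ is position divided by time, $v=\mathbf u-\xi$ is the pseudo-velocity, and $\kappa=1$. For steady flow, $v$ is the velocity $\mathbf u$, and $\kappa=0$. Set
$$U=(\rho,v,p),\qquad q=|v|,\qquad M=\frac qc,\qquad B=\frac{q^2}2+h.$$
The conservation laws of mass and momentum are
$$\operatorname{div}(\rho v)+2\kappa\rho=0,\qquad \operatorname{div}(\rho v\otimes v)+\nabla p+3\kappa\rho v=0. \tag{2.2}$$
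The energy dissipation and the entropy production are
$$\mathcal D_B=-\operatorname{div}(\rho Bv)-\kappa\rho(2B+q^2),\qquad \mathcal D_S=\operatorname{div}(\rho Sv)+2\kappa\rho S. \tag{2.3}$$

**Definition 2.1.** Let $U$ be locally bounded, with $\rho$ and $p$ locally bounded away from zero, and let (2.2) hold in distributions. Then $U$ is an *entropy solution*

- of the isentropic system, if $S\equiv0$ and $\mathcal D_B\ge0$;
- of the full system, if $\mathcal D_B=0$ and $\mathcal D_S\ge0$.

The isentropic condition is that of [6, Definition 2.1]. In both cases $\mathcal D_B,\mathcal D_S\ge0$, and we treat the two systems together. Dilating a disk $D_R$ to the unit disk replaces $\kappa$ by $\kappa R$, so we allow any $\kappa\in[0,1]$.

### 2.2. Lagrangian coordinates

Put $w=v_2/v_1$ and $V=1/(\rho v_1)$. In §2 and §3, the constants $C$ depend only on $\gamma$, on the constant $C_0$ below, and on the subdomains and orders of differentiation involved.

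**Lemma 2.2.** *Let $U$ be an entropy solution in $D_1$ with*
$$C_0^{-1}\le\rho,\,p\le C_0,\qquad q\le C_0,\qquad v_1\ge C_0^{-1}. \tag{2.4}$$
*There are a bi-Lipschitz map $(x,\theta)\mapsto(x,y(x,\theta))$ from a square $K$ onto a neighborhood of the origin, and a function $\sigma$ with $C^{-1}\le\sigma\le C$, such that, in $\mathcal D'(K)$,*
$$y_x=w,\qquad y_\theta=\sigma V, \tag{2.5}$$
$$\sigma_x=-2\kappa\sigma/v_1, \tag{2.6}$$
$$(\sigma v_2)_x+p_\theta=-3\kappa\sigma w, \tag{2.7}$$
$$\big(\sigma(v_1+pV)\big)_x-(pw)_\theta=-3\kappa\sigma, \tag{2.8}$$
$$B_x+\kappa q^2/v_1\le0,\qquad S_x\ge0. \tag{2.9}$$
*The two inequalities are equalities exactly when $\mathcal D_B=0$ and $\mathcal D_S=0$, respectively. The size of $K$ and the Lipschitz constants depend only on $C_0$.*

*Proof.* Let $m^\epsilon$ and $\rho^\epsilon$ be mollifications of $m=\rho v$ and $\rho$. Solve
$$m^\epsilon\cdot\nabla\lambda^\epsilon=2\kappa\rho^\epsilon\lambda^\epsilon,\qquad \lambda^\epsilon|_{x=0}=1,$$
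by characteristics. Since $m_1^\epsilon\ge C_0^{-2}$, the solution exists in a fixed disk, where $|\log\lambda^\epsilon|\le C$ and $\operatorname{div}(\lambda^\epsilon m^\epsilon)=0$. A weak-star limit $\lambda$ satisfies $\operatorname{div}(\lambda m)=0$.

Hence there is a Lipschitz function $\Theta$ with $\nabla\Theta=\lambda\rho(-v_2,v_1)$ and $\Theta(0)=0$. As $\Theta_y\ge C^{-1}$, the map $(x,y)\mapsto(x,\Theta)$ is bi-Lipschitz near the origin. Its inverse satisfies (2.5) with $\sigma=1/\lambda$.

For a bounded field $F$ and a Lipschitz test function $\zeta$, we have $d\xi=\sigma V\,dx\,d\theta$ and
$$\int F\cdot\nabla_\xi\zeta\,d\xi=\int\big(\sigma VF_1\,\zeta_x+(F_2-wF_1)\,\zeta_\theta\big)\,dx\,d\theta. \tag{2.10}$$
This turns (2.2) into (2.6)–(2.8), and the entropy conditions into
$$(\sigma B)_x+\kappa\sigma(2B+q^2)/v_1\le0,\qquad (\sigma S)_x+2\kappa\sigma S/v_1\ge0.$$
These contain no $\theta$-derivatives, and $\sigma$ is Lipschitz in $x$ by (2.6). We may therefore use the product rule, which gives (2.9). The steps are reversible. $\square$

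The label $\theta$ may be replaced by any increasing bi-Lipschitz function of $\theta$, with $\sigma$ changed accordingly.

**Lemma 2.3.** *Let $x=f(y)$ be a Lipschitz curve in this chart, with $|f'|$ small in terms of $C_0$. The label can be chosen so that $y(f(\theta),\theta)=\theta$. If $U(x,\theta)$ has a limit as $x\to f(\theta)$ from one side for a.e. $\theta$, then this limit satisfies*
$$\sigma V+wf'=1,\qquad\text{that is,}\qquad \sigma=\rho(v_1-v_2f'). \tag{2.11}$$

*Proof.* Since $\Theta_y\ge C^{-1}$ and $|\Theta_x|\le C$, the function $\chi(y)=\Theta(f(y),y)$ is increasing and bi-Lipschitz. Replace $\Theta$ by $\chi^{-1}\circ\Theta$. For a.e. $s$, the function $\theta\mapsto y(f(\theta)+s,\theta)$ has derivative $\sigma V+wf'$. Let $s\to0$ and use bounded convergence. $\square$

## 3. Regularity of Subsonic Entropy Solutions

**Definition 3.1.** An entropy solution is *unidirectional* in a disk if there are a unit vector $e$ and a constant $C_0>1$ such that, a.e. in the disk,
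$$C_0^{-1}\le\rho,\,p\le C_0,\qquad v\cdot e\ge C_0^{-1}.$$
It is *subsonic* there if $q\le c$ a.e., and *strictly subsonic* if $q\le(1-C_0^{-1})c$ a.e. We denote by $\mathcal R$ the union of the open disks in which it is unidirectional and strictly subsonic.

**Theorem 3.2 (Main Theorem).** *Let $U$ be a unidirectional entropy solution of the isentropic or full system in $D_R$, with $\kappa R\le1$.*

(i) *If $U$ is subsonic, then $\mathcal D_B=\mathcal D_S=0$.*

(ii) *If $U$ is strictly subsonic, then $p$ and $v/q$ are locally Lipschitz, and*
$$|\nabla p|+|\nabla(v/q)|\le \frac{C(C_0,\gamma)}R\qquad\text{in }D_{R/2}. \tag{3.1}$$
*The streamlines, that is, the integral curves of $v/q$, are $C^\infty$. Along almost every one of them, $U$ is $C^\infty$ and satisfies $v\cdot\nabla B=-\kappa q^2$ and $v\cdot\nabla S=0$.*

(iii) *If $U$ is strictly subsonic and $C^\infty$ near one point of a streamline, then it is $C^\infty$ near every point of that streamline.*

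*Proof.* We may take $R=1$ and $e=(1,0)$. After enlarging $C_0$, we work in the chart of Lemma 2.2 about an arbitrary point. The proof has five steps.

**1.** We begin with the inequality between two states.

**Lemma 3.3.** *Let $U$ and $U'$ be states with $0<q\le c$, $0<q'\le c'$, $B'\le B$, and $S'\ge S$. Then*
$$v\cdot(v'-v)+\frac{p'-p}\rho\le-\mu\Lambda,\qquad \Lambda:=B-B'+h(p',S')-h(p',S), \tag{3.2}$$
*where $\mu=\mu(U,U')$ is continuous and positive, and $\mu(U,U)=1$.*

To prove this, fix $(B,S)$ and let $\mathsf q(\tau)=\sqrt{2(B-h(\tau,S))}$ be the speed at pressure $\tau$. By (2.1),
$$\frac{d\mathsf q}{d\tau}=-\frac1{\rho\mathsf q},\qquad \frac{d^2\mathsf q}{d\tau^2}=-\frac{1-M^2}{\rho^2\mathsf q^3}.$$
A state is subsonic exactly when its speed is at most
$$q_*(B)=\Big(\frac{2(\gamma-1)}{\gamma+1}B\Big)^{1/2}.$$
Define $p_*$ by $\mathsf q(p_*)=q_*(B)$. Then $\mathsf q$ is concave for $\tau\ge p_*$, and $p\ge p_*$.

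Put $\hat p=\max\{p',p_*\}$ and $\hat q=\mathsf q(\hat p)$. If $p'\ge p_*$, then $\hat q^2=q'^2+2\Lambda$. If $p'<p_*$, then $\hat q=q_*(B)\ge q_*(B')\ge q'$. In either case $\hat q\ge q'$.

Concavity gives $q(\hat q-q)+(\hat p-p)/\rho\le0$. Since $v\cdot v'\le qq'$, it follows that
$$v\cdot(v'-v)+\frac{p'-p}\rho\le-q(\hat q-q')-\frac{\hat p-p'}\rho.$$
On the other hand, $h$ is concave in the pressure, so
$$\Lambda=\tfrac12(\hat q^2-q'^2)+h(\hat p,S)-h(p',S)\le\hat q(\hat q-q')+\frac{\hat p-p'}{\rho(p',S)}.$$
Thus (3.2) holds with $\mu=\min\{q/\hat q,\ \rho(p',S)/\rho\}$.

**2.** We prove (i). For small $t>0$, write $a^t(x,\theta)=a(x+t,\theta)$ and $\Delta a=a^t-a$. By (2.9), almost everywhere,
$$d_t:=-\Delta B-\kappa\int_0^t\Big(\frac{q^2}{v_1}\Big)^\tau d\tau\ge0,\qquad \Delta S\ge0.$$
Apply Lemma 3.3 to $(U,U^t)$, multiply by $\sigma/v_1$, and use $h_S\ge C^{-1}$. With $\mu_t=\mu(U,U^t)$, we obtain
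$$E_t:=\sigma(\Delta v_1+w\Delta v_2+V\Delta p)\le-\frac{\kappa\sigma\mu_t}{v_1}\int_0^t\Big(\frac{q^2}{v_1}\Big)^\tau d\tau-C^{-1}(d_t+\Delta S). \tag{3.3}$$

We now compute the average of $E_t$ from the conservation laws. Let $\mathbf P=(\sigma v_2,p)$ and $g=-3\kappa\sigma w$, so that $\operatorname{div}\mathbf P=g$ by (2.7). Here and in Step 3, gradients are taken in $(x,\theta)$. By (2.5),
$$E_t=\Delta(\sigma v_1)+\nabla y\cdot\Delta\mathbf P-(v_1^t+wv_2^t)\Delta\sigma.$$
Fix $0\le\zeta\in C_c^\infty(K)$. As $t\to0$, the first and third terms give, by (2.6),
$$\frac1t\int\zeta\Delta(\sigma v_1)\to-\int\sigma v_1\zeta_x,\qquad -\frac1t\int\zeta(v_1^t+wv_2^t)\Delta\sigma\to2\kappa\int\zeta\sigma(1+w^2).$$
For the second term, test $\operatorname{div}\Delta\mathbf P=\Delta g$ with the Lipschitz function $y\zeta$:
$$\frac1t\int\zeta\nabla y\cdot\Delta\mathbf P=-\frac1t\int\big(y\nabla\zeta\cdot\Delta\mathbf P+y\zeta\,\Delta g\big)\to\int\big((y\nabla\zeta)_x\cdot\mathbf P+(y\zeta)_x\,g\big).$$
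Testing $\operatorname{div}\mathbf P=g$ with $y\zeta_x$ shows that this limit equals
$$\int\big(w\nabla\zeta\cdot\mathbf P-\zeta_x\nabla y\cdot\mathbf P+w\zeta g\big)=\int\big(pw\,\zeta_\theta-\sigma pV\zeta_x-3\kappa\sigma w^2\zeta\big).$$
Adding the three limits and using (2.8), we find
$$\lim_{t\to0}\frac1t\int\zeta E_t=\kappa\int\zeta\sigma\big(-3+2(1+w^2)-3w^2\big)=-\kappa\int\zeta\sigma\frac{q^2}{v_1^2}. \tag{3.4}$$

The functions $\mu_t$ are bounded and tend to $1$ in measure. Hence the first term on the right of (3.3), multiplied by $\zeta/t$ and integrated, has the same limit (3.4). Therefore
$$\frac1t\int\zeta(d_t+\Delta S)\to0.$$
In distributions, $d_t/t\to-B_x-\kappa q^2/v_1$ and $\Delta S/t\to S_x$. Both limits are nonnegative, so both vanish. This proves (i).

**3.** From now on, $U$ is strictly subsonic. By Step 2, $Y=(B,S,\sigma)$ is Lipschitz in $x$.

For fixed $(B,S)$, we have $v_1=\mathsf v(v_2,p):=\sqrt{\mathsf q(p)^2-v_2^2}$ on the convex set $\{p>p_*,\ |v_2|<\mathsf q(p)\}$, and $\nabla\mathsf v=-(w,V)$. Let dots denote variations at fixed $(B,S)$, so that $v\cdot\dot v=-\dot p/\rho$. Differentiating $\mathsf v^2/2=B-h-v_2^2/2$ twice gives
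$$\dot w\dot v_2+\dot V\dot p=\frac1{v_1}\Big(|\dot v|^2-\frac{\dot p^2}{\rho^2c^2}\Big)\ge\frac{1-M^2}{v_1}|\dot v|^2. \tag{3.5}$$
Thus $\mathsf v$ is uniformly concave on compact subsets of this set.

We have $|\Delta B|\le Ct$ and $\Delta S=0$. For small $t$, both $(v_2,p)$ and $(v_2^t,p^t)$ therefore satisfy
$$p-p_*\ge C^{-1},\qquad \mathsf q(p)-|v_2|\ge C^{-1},$$
with $p_*$ and $\mathsf q$ determined by $(B,S)$. By concavity of $\mathsf q$, so does the segment between them. With $n_t=|\Delta v_2|+|\Delta p|$, it follows that
$$\nabla\Delta y\cdot\Delta\mathbf P\ge C^{-1}n_t^2-Ct^2,\qquad |\Delta\mathbf P|+|\Delta g|\le C(n_t+t),\qquad |\Delta y|\le Ct.$$
Testing $\operatorname{div}\Delta\mathbf P=\Delta g$ with $\zeta^2\Delta y$ gives $\int\zeta^2n_t^2\le Ct^2$. Hence $U_x\in L^2_{\rm loc}$.

Put $Z=(w,p)$. The state $U$ and the vector $\mathcal A=(\sigma V,-\sigma v_2)$ are smooth functions of $(Z,Y)$. By (2.5) and (2.7),
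$$Z_\theta=\mathcal A(Z,Y)_x+\mathbf g,\qquad \mathbf g=(0,-3\kappa\sigma w). \tag{3.6}$$
Thus $Z\in H^1_{\rm loc}$, and
$$Z_\theta=AZ_x+F,\qquad Y_x=N, \tag{3.7}$$
where $A=\partial_Z\mathcal A$, $F$, and $N$ are smooth functions of $(Z,Y)$. For $z=(\dot w,\dot p)$, inequality (3.5) yields
$$\det(Az,z)=\sigma(\dot V\dot p+\dot v_2\dot w)\ge C^{-1}|z|^2. \tag{3.8}$$

**4.** We prove (ii). All estimates in this step are local. By Lemma A.1(i), $Z\in W^{1,2+\varepsilon}\subset C^\alpha$ with $\alpha=\varepsilon/(2+\varepsilon)$. Decrease $\varepsilon$ so that $1/\alpha$ is not an integer.

Suppose that $|\Delta Z|\le Ct^\beta$ for some $\beta\le1$. Then $|\Delta A|+|\Delta F|\le Ct^\beta$, and the bounded function $W=t^{-\beta}\Delta Z$ solves
$$W_\theta=AW_x+t^{-\beta}(\Delta A\,Z_x^t+\Delta F).$$
The last term is bounded in $L^{2+\varepsilon}$. Hence $W$ is bounded in $W^{1,2+\varepsilon}$, and $|\Delta\Delta Z|\le Ct^{\beta+\alpha}$.

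This bound on second differences implies $|\Delta Z|\le Ct^{\min\{\beta+\alpha,1\}}$ when $\beta+\alpha\ne1$; see [2, Lemma 5.6]. Starting from $\beta=\alpha$, we reach $\beta=1$ in finitely many steps. One more step gives $Z_x\in W^{1,2+\varepsilon}$.

Now suppose that $Z_j:=\partial_x^jZ\in W^{1,2+\varepsilon}$ for $j\le k$, where $k\ge1$. Differentiating (3.7) gives
$$(Z_k)_\theta=A(Z_k)_x+F_k,$$
with $F_k$ a smooth function of $(Y,Z,\dots,Z_k)$. Here $A_x\in L^\infty$ and $(F_k)_x\in L^{2+\varepsilon}$. Lemma A.1(i), applied to $\Delta Z_k/t$, gives $Z_{k+1}\in W^{1,2+\varepsilon}$.

Thus all $Z_k$ are bounded, and their equations show that they are all Lipschitz. Since the chart is bi-Lipschitz, (3.1) follows. The streamlines are the graphs $x\mapsto y(x,\theta)$, which are smooth because $y_x=w$. The remaining assertions of (ii) follow from $Y_x=N$.

**5.** We prove (iii). Suppose that $U$ is smooth near a point of the chart with abscissa $x_0$. Normalize the label on $\{x=x_0\}$ by Lemma 2.3. By (2.11), $Y(x_0,\cdot)$ is then smooth.

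Consider a thin rectangle about the streamline through this point. If $Z\in C^{k,\alpha}$ there, the ordinary differential equation $Y_x=N(Z,Y)$ gives $Y\in C^{k,\alpha}$, and Lemma A.1(ii) gives $Z\in C^{k+1,\alpha}$. Hence $Z$, $Y$, and $y$ are smooth in the rectangle, and $U$ is smooth in $\xi$.

The points of a streamline near which $U$ is smooth therefore form an open and closed subset of it. This proves (iii). $\square$

**Remark 3.4.** Part (ii) is optimal. In an annulus, take any measurable functions $\rho(r)$ and $q(r)$ bounded above and away from zero. The circular flow with speed $q$ and $p'(r)=\rho q^2/r$ solves the steady full system, and is strictly subsonic if $p$ is large. So $\rho$, $q$, and $\nabla p$ need not be better than bounded.

Shocks show that the subsonic hypothesis is needed. A hypothesis on the direction is also needed in (ii): rescaled copies of a compactly supported vortex, accumulating at a point in a gas at rest, form a steady subsonic entropy solution with discontinuous pressure. We do not know whether it is needed in (i).

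**Remark 3.5.** Theorem 3.2 also holds for bounded incompressible flows that satisfy the local energy inequality and $v\cdot e\ge C_0^{-1}$. Take $\rho=1$, $h=p$, and $M=0$. Lemma 3.3 is replaced by the identity
$$v\cdot(v'-v)+p'-p=B'-B-\tfrac12|v'-v|^2,$$
and the rest of the proof is unchanged. This contrasts with the flexibility found in [10].

## 4. Regularity of Transonic Shocks

Let $U^-$ be a $C^\infty$ solution near the origin, with $v_1^-(0)>c^-(0)$. We recall some standard facts about shocks [12].

For $(\xi,b)$ near $(0,0)$, the Rankine–Hugoniot conditions across a line with normal $n=(1,-b)/\sqrt{1+b^2}$ connect $U^-(\xi)$ to exactly one other state $\mathcal U(\xi,b)$. It depends smoothly on $(\xi,b)$, and its velocity is $v^--jn$ with $j>0$. Both $j$ and the downstream pressure depend on $b$ only through $v^-\cdot n$, and the pressure has a positive derivative with respect to $v^-\cdot n$.

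We assume that $U_0^+=\mathcal U(0,0)$ satisfies $q<c$. Let $\vartheta$ be the flow angle of $\mathcal U(0,b)$, and put $\pi_b=p_b/(\rho q^2)$, where the subscript denotes the $b$-derivative. We call the shock *nondegenerate* if, at $b=0$,
$$\vartheta_b^2-2\tan\vartheta\;\vartheta_b\pi_b-(1-M^2)\pi_b^2\ne0. \tag{4.1}$$

For a normal shock, $\pi_b=0$ and $\vartheta_b\ne0$ (see Step 1 below), so (4.1) holds. For a given upstream state, the left side of (4.1) is analytic in the inclination of the shock, and the transonic inclinations stay away from the Mach angle. Hence at most finitely many of them are degenerate.

**Theorem 4.1.** *Let $U$ be an entropy solution near the origin that equals $U^-$ in $\{x<f(y)\}$, where $f(0)=0$. Assume one of the following.*

(i) *$f\in C^1$, $f'(0)=0$, and $U$ extends continuously from the right to $\{x\ge f(y)\}$, with value $U_0^+$ at the origin.*

(ii) *Condition (4.1) holds, $f$ is Lipschitz, $|f'|\le\delta$, and $|U-U_0^+|\le\delta$ a.e. in $\{x>f(y)\}$. Here $\delta>0$ is a small constant depending only on $\gamma$ and $U^-$.*

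*Then, near the origin, $f\in C^\infty$ and $U\in C^\infty(\{x\ge f(y)\})$.*

*Proof.* Steps 1–2 prove the theorem under (i), and Steps 3–5 reduce (ii) to (i). Constants may now depend on $U^-$.

**1.** Condition (2.4) holds on both sides of the shock near the origin. Take the chart of Lemma 2.2, normalized by Lemma 2.3. The shock becomes $\{s=0\}$, where $s=x-f(\theta)$. Applying (2.11) on the upstream side gives
$$\sigma=\rho^-(v_1^--v_2^-f')\qquad\text{on }\{s=0\}. \tag{4.2}$$
Theorem 3.2 applies in $\{s>0\}$. There (3.6)–(3.8) hold, and $|\nabla Z|\le C/s$.

Let $\mathcal Z(\xi,b)$ be the value of $Z$ at the state $\mathcal U(\xi,b)$, and let $z_0=\partial_b\mathcal Z(0,0)$. We claim that $z_0\ne0$. At $b=0$ we have $\partial_b(v^-\cdot n)=-v_2^-$. If $v_2^-\ne0$, then $p_b\ne0$. If $v_2^-=0$, then $p_b=j_b=0$, the downstream velocity has derivative $(0,j)$, and $w_b=j/v_1\ne0$.

Choose a vector $z_1$ with $\det(z_0,z_1)>0$. Let $G(\xi,\cdot)$ be the local inverse of the map
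$$(b,b')\mapsto\mathcal Z(\xi,b)+b'z_1.$$

**2.** Assume (i), and put $W=G(x,y(x,\theta),Z)$. The Rankine–Hugoniot conditions give $U=\mathcal U(\xi,f')$ on the shock, so
$$W=(f',0)\qquad\text{on }\{s=0\}.$$
By (2.5) and (3.7),
$$W_\theta=\tilde AW_x+\tilde F,\qquad \tilde A=G_ZAG_Z^{-1},$$
where $\tilde A$ and $\tilde F$ are smooth functions of $(x,y,Z,Y)$. Since $\det G_Z>0$, the matrix $\tilde A$ satisfies (3.8). By Lemma A.1(iii), $W$ is $C^\alpha$ up to the shock. Thus $Z\in C^\alpha$ and $f\in C^{1,\alpha}$.

Suppose that $f\in C^{k+1,\alpha}$ and that $Z$ is locally $C^{k,\alpha}$ in a rectangle $\{0\le s<r,\ |\theta|<r\}$. By (4.2) and $U=\mathcal U(\xi,f')$, the values of $Y$ on the shock are $C^{k,\alpha}$ in $\theta$. The equation $Y_x=N$ then gives $Y\in C^{k,\alpha}$, and (2.5) gives $y\in C^{k+1,\alpha}$.

Hence $\tilde A,\tilde F\in C^{k,\alpha}$, and Lemma A.1(iii) gives $W\in C^{k+1,\alpha}$. Therefore $Z\in C^{k+1,\alpha}$ and $f'=W_1|_{s=0}\in C^{k+1,\alpha}$. By induction, $f$, $Z$, $Y$, and $y$ are smooth, which proves the assertion.

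**3.** Assume (ii). From now on we use the coordinates $(s,\theta)$, in a neighborhood of the origin of size at most $\delta^2$. We first show that $U$ has a strong trace.

Since $Y_s=N$ is bounded, $Y$ has a trace $Y_0(\theta)$, and $|Y-Y_0|\le Cs$. By (ii) and (4.2), $(Z,Y)$ stays within $C\delta$ of a constant corresponding to $U_0^+$. Let $A_0$ be the value of $A$ at that constant. By (3.8), $A_0$ has no real eigenvalue.

Equation (3.6) becomes $Z_\theta=(\mathcal A+f'Z)_s+\mathbf g$. Thus there is a Lipschitz map $\Psi$ with
$$\Psi_s=Z,\qquad \Psi_\theta=\mathcal A(Z,Y)+f'Z+\int_0^s\mathbf g\,ds'. \tag{4.3}$$

Let $\theta_0$ be a Lebesgue point of $f'$, $Y_0$, and $\Psi_\theta(0,\cdot)$. Put
$$\hat{\mathcal A}(z)=\mathcal A(z,Y_0(\theta_0))+f'(\theta_0)z.$$
The derivative of $\hat{\mathcal A}$ is $A_0+O(\delta)$, and $\Psi_\theta(0,\cdot)$ is the weak limit of $\Psi_\theta(s,\cdot)$. Hence there is a unique $Z^*$, within $C\delta$ of $\mathcal Z(0,0)$, such that $\hat{\mathcal A}(Z^*)=\Psi_\theta(0,\theta_0)$.

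Consider the rescalings $Z(rs,\theta_0+r\theta)$ and $r^{-1}(\Psi(rs,\theta_0+r\theta)-\Psi(0,\theta_0))$. Since $|\nabla Z|\le C/s$, they converge locally uniformly in $\{s>0\}$, along subsequences $r\to0$, to limits $Z_\infty$ and $\Psi_\infty$. The Lipschitz map
$$\Psi^*=\Psi_\infty-sZ^*-\theta\hat{\mathcal A}(Z^*)$$
vanishes on $\{s=0\}$ and satisfies
$$\Psi^*_s=Z_\infty-Z^*,\qquad \Psi^*_\theta=\hat{\mathcal A}(Z_\infty)-\hat{\mathcal A}(Z^*)=(A_0+O(\delta))\Psi^*_s.$$
By (3.8), $\det(\Psi^*_\theta,\Psi^*_s)\ge C^{-1}|\nabla\Psi^*|^2$. The extension of $\Psi^*$ by zero is therefore quasiregular in the plane. A nonconstant quasiregular map is open and discrete [1, §5.5], so $\Psi^*\equiv0$. Thus $Z(s,\theta_0)\to Z^*$ as $s\to0$.

So $U$ has limits from both sides for a.e. $\theta$. By (2.10) and (2.11), the flux of each conserved field $F$ through $\{s=0\}$ is $F_1-f'F_2$ on either side. The Rankine–Hugoniot conditions therefore hold a.e., and the downstream trace is $\mathcal U(\xi,f')$.

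**4.** We next control the oscillation of $f'$ by that of $Z$. Fix a shock point $P$ with label $\theta_0$. Let $I_r=(\theta_0-r,\theta_0+r)$ and $T_r=(0,r)\times I_r$, and denote averages by $\langle\cdot\rangle$. For a small fixed $b_0$, define
$$E(r)=\min_{|b|\le b_0}\big\langle|Z-\mathcal Z(P,b)|^2\big\rangle_{T_r}.$$
Then $E(r)\le C\delta^2$, and a minimizer satisfies $|b|\le C\delta$. For this $b$, put $\bar Z=(\bar w,\bar p)=\mathcal Z(P,b)$, and now let $W=Z-\bar Z$. By Step 3,
$$W(0,\theta)=(f'-b)\big(z_0+O(\delta)\big)+O(r)\qquad\text{on }I_r. \tag{4.4}$$

Consider
$$H(Z,Y)=\sigma\big(v_1+(p-\bar p)V+\bar wv_2\big),\qquad \mathcal H=H(Z,Y)-H(\bar Z,Y)+f'W_1W_2.$$
Add (2.8), $\bar w$ times (2.7), and $-\bar p$ times the identity $(\sigma V)_x-w_\theta=0$. Since $Y_x$ is bounded, the result in the coordinates $(s,\theta)$ is
$$\mathcal H_s-(W_1W_2)_\theta=O(1). \tag{4.5}$$

At fixed $Y$ we have $dv_1=-w\,dv_2-V\,dp$, and so
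$$dH=\sigma\big((p-\bar p)\,dV-(w-\bar w)\,dv_2\big).$$
Hence $\mathcal H=\mathcal Q(W)+O(\delta|W|^2)$, where
$$\mathcal Q(\dot w,\dot p)=\tfrac\sigma2(\dot p\dot V-\dot w\dot v_2)$$
is evaluated at $U_0^+$, with dots as in (3.5). With $\dot\pi=\dot p/(\rho q^2)$, we compute
$$\dot w=\frac{\dot\vartheta}{\cos^2\vartheta},\qquad \dot v_2=q(\dot\vartheta\cos\vartheta-\dot\pi\sin\vartheta),\qquad \dot V=V\big((1-M^2)\dot\pi+\dot\vartheta\tan\vartheta\big).$$
Thus $\mathcal Q(z_0)$ is $-\sigma q/(2\cos\vartheta)$ times the left side of (4.1), and is not zero.

Test (4.5) with a nonnegative cutoff $\zeta$ that equals $1$ on $T_{r/2}$ and vanishes near the three sides of $T_r$ away from the shock. This gives
$$\Big|\int\zeta\mathcal H\big|_{s=0}\,d\theta\Big|\le Cr\big(E(r)+r\big).$$
By (4.4), for small $\delta$,
$$\big\langle|f'-b|^2\big\rangle_{I_{r/2}}\le C\big(E(r)+r\big). \tag{4.6}$$

**5.** Finally, we show that $E(r)$ decays. Set
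$$\Phi=\Psi-s\bar Z-\int_{\theta_0}^\theta\big(\mathcal A(\bar Z,Y_0)+f'\bar Z\big)\,d\theta'.$$
By (4.3), in $T_r$ and on $\{s=0\}$,
$$\Phi_s=W,\qquad \Phi_\theta=A_0W+\mathbf e,\qquad |\mathbf e|\le C(\delta|W|+r).$$

Choose a unit vector $\ell$ orthogonal to $A_0z_0$, and put $\varphi=\ell\cdot\Phi$. Then
$$\nabla\varphi=LW+O(|\mathbf e|),\qquad Lz:=(\ell\cdot z,\ \ell\cdot A_0z).$$
Since $A_0$ has no real eigenvalue, $L$ is invertible and the operator
$$\mathcal L=\partial_\theta^2-(\operatorname{tr}A_0)\,\partial_s\partial_\theta+(\det A_0)\,\partial_s^2$$
is elliptic. Apply $\partial_\theta-((\operatorname{tr}A_0)I-A_0)\partial_s$ to the equation $\Phi_\theta-A_0\Phi_s=\mathbf e$. By the Cayley–Hamilton theorem, $\mathcal L\varphi=\operatorname{div}\mathbf h$ with $|\mathbf h|\le C|\mathbf e|$. By (4.4) and the choice of $\ell$,
$$|\varphi_\theta(0,\theta)|\le C(\delta|f'-b|+r).$$

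Let $\varphi_1$ solve $\mathcal L\varphi_1=\operatorname{div}\mathbf h$ in $T_{r/2}$, with the boundary values of the $s$-independent function $\varphi(0,\theta)$. The energy estimate and (4.6) give
$$\big\langle|\nabla\varphi_1|^2\big\rangle_{T_{r/2}}\le C\big(\delta^2E(r)+r\big).$$

The function $\varphi_0=\varphi-\varphi_1$ solves $\mathcal L\varphi_0=0$ and vanishes on $\{s=0\}$. Its gradient at $(0,\theta_0)$ is normal to the boundary, so it equals $\beta Lz_0$ for some real $\beta$. Boundary estimates for $\mathcal L$ give, for $\lambda\le1/4$,
$$\beta^2\le C\big(E(r)+r\big),\qquad |\nabla\varphi_0-\beta Lz_0|^2\le C\lambda^2\big(E(r)+r\big)\quad\text{in }T_{\lambda r}.$$
In particular, $|\beta|\le C\delta$ and $\mathcal Z(P,b+\beta)=\bar Z+\beta z_0+O(\delta|\beta|)$. Using $b+\beta$ as a competitor, we obtain
$$E(\lambda r)\le C(\lambda^2+\delta^2\lambda^{-2})E(r)+C\lambda^{-2}r.$$
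Choose $\lambda$, and then $\delta$, so that the coefficient of $E(r)$ is at most $1/4$. Iteration gives $E(r)\le C_1r^{2\alpha}$ for some $\alpha>0$ and $C_1$, uniformly for $P$ near the origin.

The minimizing constants at successive scales therefore converge to a limit $Z_P$, and
$$\big\langle|Z-Z_P|^2\big\rangle_{T_r}\le C_2r^{2\alpha}.$$
Together with $|\nabla Z|\le C/s$, this yields $|Z(s,\theta_0)-Z_P|^4\le C_3s^{2\alpha}$. So $Z$ is continuous up to the shock.

It follows that $f'=G_1(\xi,Z)$ and $Y_0$ are continuous. Then $Y$ is continuous because $Y_s=N$, and so is $U$. After a small rotation of the axes, (i) holds. $\square$

We do not know whether (4.1) can be removed from (ii).

## 5. Applications to Riemann Problems and Shock Reflection

### 5.1. Self-similar solutions of small amplitude

The following statement requires no information about the wave pattern.

**Theorem 5.1.** *Let $U$ be a self-similar entropy solution of either system, with $|\mathbf u-\bar{\mathbf u}|\le\epsilon$ and $|c-\bar c|\le\epsilon$ a.e. for some constants $\bar{\mathbf u}$, $\bar c$, and $\epsilon$. Then every point of its domain with*
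$$\epsilon<|\xi-\bar{\mathbf u}|<\bar c-2\epsilon$$
*belongs to $\mathcal R$. Hence all the conclusions of Theorem 3.2 hold locally in this annulus.*

*Proof.* Near such a point $\xi_0$, take $e=(\bar{\mathbf u}-\xi_0)/|\bar{\mathbf u}-\xi_0|$. Then
$$v\cdot e\ge|\xi_0-\bar{\mathbf u}|-\epsilon-|\xi-\xi_0|,\qquad c-q\ge\bar c-2\epsilon-|\xi-\bar{\mathbf u}|.$$
Both right sides are bounded below by a positive number in a small disk. $\square$

The solutions of [8] oscillate throughout a region that is a strip in the self-similar plane, but they are not themselves self-similar. Theorem 5.1 shows that, inside the annulus, no self-similar entropy solution can have such oscillations in its flow direction.

### 5.2. Regular shock reflection

We use the regular reflection solutions of [6, Definitions 4.3 and 4.7]. These are self-similar entropy solutions of the isentropic system, constant in $(\rho,\mathbf u)$ on each of finitely many regions outside a bounded Lipschitz domain $\Omega$. We need the following properties, where $\nu$ is the outer normal to $\Omega$.

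- The boundary of $\Omega$ consists of walls with the slip condition, a $C^1$ shock $\Gamma$, and possibly sonic arcs.
- The solution is continuous in $\overline\Omega$ near $\Gamma$ and the sonic arcs, and $v\cdot\nu<0$ on these curves.
- In the relative interior of $\Gamma$, the flow on the $\Omega$-side satisfies $q<c$.
- The shock is not straight, and $v$ has a nonzero tangential component at one of its endpoints.

The last property is derived from the definitions in [6, Remark 4.4 and Step 3 of the proof of Theorem 4.10].

**Theorem 5.2.** *Let $U$ be a regular reflection solution, symmetric or not, for any admissible wedge angle.*

(i) *The relative interior of $\Gamma$ is $C^\infty$, and $U$ is $C^\infty$ up to it. Moreover, $U$ is $C^\infty$ near each streamline that issues from it, for as long as the streamline remains in $\mathcal R$.*

(ii) *If $\rho$ is bounded away from zero in $\Omega$, then $v\notin H^1(\Omega)$.*

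Thus hypotheses (i) and (ii) of [6, Theorems 4.6 and 4.10] can be dropped.

*Proof.* Part (i) follows from Theorem 4.1(i) and Theorem 3.2(iii). For (ii), we follow the argument of [6, 26], using a bounded renormalization so that no smoothness is needed elsewhere on $\partial\Omega$.

**1.** The vorticity $\omega=\partial_xv_2-\partial_yv_1$ does not vanish identically on $\Gamma$. Indeed, on each side of $\Gamma$,
$$\nabla B+v+\omega(-v_2,v_1)=0,$$
and $\omega=0$ upstream. The tangential velocity is continuous across $\Gamma$. So if $\omega\equiv0$ on $\Gamma$, the jump $[B]$ is constant. The Rankine–Hugoniot conditions give
$$[B]=[h]-\frac{[p]}2\Big(\frac1{\rho^+}+\frac1{\rho^-}\Big),\qquad \frac{d[B]}{dp^+}=\frac12\Big[\frac1\rho\Big]\Big(1-\frac{(v^+\cdot\nu)^2}{(c^+)^2}\Big)<0.$$
Hence $p^+$ is constant, and so is $d=|(\mathbf u^--\xi)\cdot\nu|$.

Differentiating along $\Gamma$ shows that the product of the curvature and the tangential velocity vanishes. Wherever the curvature is nonzero, $\Gamma$ therefore lies on the circle of radius $d$ about $\mathbf u^-$. Since the curvature is continuous, $\Gamma$ is either straight or an arc of this circle. Both cases are excluded by the last property above.

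**2.** Suppose that $v\in H^1(\Omega)$. Testing the mass equation with $v_j\zeta$ and using the momentum equation gives
$$\nabla p=-\rho(v\cdot\nabla v+v)\in L^2(\Omega).$$
Hence $\rho$ and $m=\rho v$ belong to $H^1(\Omega)$, and the trace of $m$ satisfies $m\cdot\nu\le0$ on $\partial\Omega$.

Taking the curl of $v\cdot\nabla v+v+\nabla h=0$ gives $\operatorname{div}(\omega v)+\omega=0$. Thus $X=\omega/\rho\in L^2(\Omega)$ solves $m\cdot\nabla X=\rho X$. Since $m\in H^1$ has bounded divergence, this equation can be renormalized [14]. For smooth $\phi\ge0$ with $\phi'$ compactly supported,
$$\operatorname{div}(\phi(X)m)=g_\phi:=\rho\big(X\phi'(X)-2\phi(X)\big)\qquad\text{in }\mathcal D'(\Omega).$$

In a boundary chart where $\Omega=\{y>a(x)\}$, test this with $\zeta\min\{1,(y-a(x))/\epsilon\}$, where $\zeta\ge0$ is a cutoff. The functions $m(x,a(x)+s)$ converge in $L^2$ to the trace as $s\to0$, and $\phi(X)$ is bounded and nonnegative. Letting $\epsilon\to0$, we obtain
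$$\int_\Omega\big(\phi(X)m\cdot\nabla\zeta+g_\phi\zeta\big)\le0.$$
If $\zeta$ is supported near an interior point of $\Gamma$, the left side equals $\int_\Gamma\zeta\phi(X)\,m\cdot\nu\,dl$, by part (i).

Take a partition of unity on $\overline\Omega$ with one member $\zeta_0$ supported near, and positive at, a point of $\Gamma$ where $X\ne0$. Summing gives
$$\int_\Omega g_\phi\le\int_\Gamma\zeta_0\,\phi(X)\,m\cdot\nu\,dl.$$

Now let $\phi(X)=k^2\phi_1(X/k)$, where $\phi_1(X)=X^2$ for $|X|\le1$ and $\phi_1$ is constant for $|X|\ge2$. Then $|g_\phi|\le CX^2\mathbf 1_{\{|X|>k\}}$, so the left side tends to zero as $k\to\infty$. For large $k$, the right side is a fixed negative number. This is a contradiction. $\square$

Part (i) is local. It applies equally to the transonic shocks in the Prandtl, Lighthill, and four-shock configurations of [6, §4.2–§4.4], and to their counterparts for the full system.

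### 5.3. Slip lines and entire steady flows

**Theorem 5.3.** *Let $U$ be an entropy solution of either system.*

(i) *Suppose that, in an open subset of $\mathcal R$, $U$ is continuous up to a $C^1$ curve from each side and jumps across it. Then the curve is a streamline and is $C^\infty$.*

(ii) *If $U$ is steady, and is unidirectional and strictly subsonic in all of $\mathbb R^2$ with one vector $e$ and one constant $C_0$, then it is a parallel shear flow with constant pressure.*

*Proof.* In (i), the pressure is continuous by Theorem 3.2. A nonzero mass flux through the curve would force $[v]=0$ and $[\rho]=0$. So the curve is tangent to $v$, and Theorem 3.2(ii) applies.

In (ii), letting $R\to\infty$ in (3.1) shows that $p$ and $v/q$ are constant. Since $B$ and $S$ are constant along streamlines, so is $U$. $\square$

Part (i) applies to subsonic slip lines with both streams moving the same way, such as the Lipschitz discontinuities constructed in [7]. Part (ii) is a counterpart, for compressible entropy solutions, of the Liouville theorem of Hamel and Nadirashvili [21], under a stronger hypothesis on the flow direction.

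## Appendix A. Estimates for First-Order Elliptic Systems

**Lemma A.1.** *Let $A$ be a measurable $2\times2$ matrix field with $|A|\le C_1$ and $\det(Az,z)\ge C_1^{-1}|z|^2$. Let $W\in H^1_{\rm loc}$ solve $W_\theta=AW_x+F$.*

(i) *There is $\varepsilon=\varepsilon(C_1)>0$, which may be decreased, such that for concentric squares $K'\Subset K$,*
$$\|W\|_{W^{1,2+\varepsilon}(K')}\le C\big(\|W\|_{L^2(K)}+\|F\|_{L^{2+\varepsilon}(K)}\big).$$

(ii) *If $A,F\in C^{k,\alpha}$, with $k\ge0$ and $0<\alpha<1$, then $W\in C^{k+1,\alpha}_{\rm loc}$.*

(iii) *Let the equation hold on one side of a Lipschitz curve $x=f(\theta)$, with $F$ bounded. Suppose that $W$ is continuous up to the curve and that $W_2=0$ on it. Then $W$ is locally Hölder continuous up to the curve. If also $f\in C^{k+1,\alpha}$ and $A,F\in C^{k,\alpha}$ up to the curve, then $W$ is locally $C^{k+1,\alpha}$ up to it.*

*Proof.* Taking $z=(1,0)$ gives $-A_{21}\ge C_1^{-1}$. We can therefore solve the system for $\nabla W_1$:
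$$(\partial_\theta W_1,-\partial_xW_1)=a\nabla W_2+\mathbf f. \tag{A.1}$$
Here $a$ is a smooth function of $A$, and $\mathbf f$ is linear in $F$ with coefficients smooth in $A$. When $F=0$, we have the algebraic identity
$$a\nabla W_2\cdot\nabla W_2=\det(W_\theta,W_x)=\det(AW_x,W_x)\ge C^{-1}|\nabla W_2|^2.$$
Thus $a$ is bounded and uniformly positive definite. Taking the divergence of (A.1) gives
$$\operatorname{div}(a\nabla W_2+\mathbf f)=0.$$

For this scalar equation, the estimate in (i) is Meyers' theorem [25], and (ii) is the Schauder estimate [20, Chapters 6 and 8]. By (A.1), both pass from $W_2$ to $W_1$.

For (iii), flatten the curve by $s=x-f(\theta)$, which preserves the form of the scalar equation. Test it with $\zeta^2(\pm W_2-\eta)_+$, where $\zeta$ is a cutoff and $\eta>0$. These functions vanish near the curve. Letting $\eta\to0$ shows that $W_2\in H^1$ up to the curve, with zero trace.

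The odd extension of $W_2$ solves an equation of the same type, so Meyers' theorem gives $\nabla W_2\in L^{2+\varepsilon}$ up to the curve. By (A.1), the same holds for $\nabla W_1$, and $W$ is Hölder continuous. The last assertion follows from the boundary Schauder estimates for the Dirichlet problem [20, Corollary 8.36 and Theorem 6.19] and (A.1). $\square$
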